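\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}

\title{A Bourgain--Chang theorem for commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative ring which is reduced and torsion-free, such as $\C^d$ with coordinatewise operations. We prove that for every finite set $A\subseteq R$ and every $k\geq 2$, the $k$-fold sumset and product set satisfy
\[ \max\{|kA|,|A^{(k)}|\}\geq |A|^{1+c(\log k)^{1/6}}, \]
where $c>0$ is absolute. Neither hypothesis on $R$ can be dropped. Earlier estimates for $\C^d$ had exponents which deteriorate as $d$ grows, even when $k=2$. We also show that approximate subrings of torsion-free rings are covered by few cosets of a nilpotent subring, with polynomial bounds in the commutative case and quasipolynomial bounds in general. The main argument combines the subspace theorem with two applications of the weak polynomial Freiman--Ruzsa theorem, one additive and one multiplicative.
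\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the sum-product phenomenon in rings with many zero divisors. For a finite subset $A$ of a ring $R$ and for $k\in\N$, let
\[ kA=\{a_1+\dots+a_k : a_1,\dots,a_k\in A\} \ \ \text{and} \ \ A^{(k)}=\{a_1\cdots a_k : a_1,\dots,a_k\in A\}. \]
One would like to know for which rings these two sets cannot both be small. The example to keep in mind is $R=\C^d$ with coordinatewise operations, that is, the ring of $d\times d$ diagonal matrices.

When $d=1$, a good deal is known. Erd\H{o}s--Szemer\'edi \cite{ES1983} proved that
\begin{equation}\label{es}
\max\{|A+A|,|A\cdot A|\}\gg |A|^{1+c}
\end{equation}
for finite $A\subseteq\Z$ and some $c>0$. Over $\R$, any exponent below $135/101$ is admissible \cite{ZWZ2026}, while Bloom--Sawin--Schildkraut--Zhelezov \cite{BSSZ2026} have shown that exponents close to $2$ are not. A phenomenon of a different kind was discovered by Bourgain--Chang \cite{BC2004}: for every $b$ there is some $k$ such that
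\begin{equation}\label{bc}
\max\{|kA|,|A^{(k)}|\}\geq |A|^{b}
\end{equation}
for all finite $A\subseteq\Z$. Their bounds were improved by P\'alv\"olgyi--Zhelezov \cite{PZ2021}. Following work of Chang \cite{Ch2009}, Mudgal \cite{Mu2024} derived \eqref{bc} over $\R$ from the weak polynomial Freiman--Ruzsa conjecture, which was then proved by Gowers--Green--Manners--Tao \cite{GGMT2025}. As recorded in \cite{BSSZ2026}, this route gives $b=(\log k)^{c}$. Harrison--Mudgal--Schmidt \cite{HMS2026} have extended \eqref{bc} to $\C$ and to one-dimensional algebraic groups.

Much less is known in the presence of zero divisors. Chang \cite{Ch2007} proved \eqref{es} for real symmetric $d\times d$ matrices, with $c$ depending on $d$. Tao \cite{Ta2009} developed a theory valid in any ring for sets which encounter few zero divisors; when it is applied to products of $d$ fields, the exponents again depend on $d$. For finite $A\subseteq\R^d$, Mudgal \cite{Mu2021} showed that
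\begin{equation}\label{diag}
|A+A|+|A\cdot A|\gg_d |A|^{1+\delta/d} \qquad (\delta<1/3+5/5277).
\end{equation}
As for \eqref{bc}, projecting $A\subseteq\C^d$ to its richest coordinate gives the exponent $b/d$, which says nothing until $k$ is large in terms of $d$.

This leaves the problem of whether the dependence on $d$ is genuine. Do \eqref{es} and \eqref{bc} hold in $\C^d$ uniformly in $d$, and more generally, in which commutative rings do they hold? Our main result answers these questions. Recall that a ring is \emph{reduced} if it has no non-zero nilpotent elements, and \emph{torsion-free} if its additive group is torsion-free.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. For every reduced, torsion-free commutative ring $R$, every finite, non-empty set $A\subseteq R$ and every integer $k\geq2$, one has
\[ \max\{|kA|,|A^{(k)}|\}\geq |A|^{1+c(\log k)^{1/6}}. \]
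\end{theorem}

Thus \eqref{es} and \eqref{bc} hold in all of these rings with the same constants, and no assumption is made on the zero divisors in $A$ or in $A-A$. To our knowledge, this is new even for $k=2$ and $R=\Z^d$. The theorem applies, for instance, to complex-valued functions on an arbitrary set, to commuting normal matrices of any size, and to the integral group ring of any abelian group. Its hypotheses describe exactly the commutative rings for which such a statement is true.

\begin{Proposition}\label{opt}
Let $R$ be a commutative ring which is not reduced or is not torsion-free. Then for all $k\geq2$ and $\varepsilon>0$, there is a finite set $A\subseteq R$ with $|A|\geq2$ and $\max\{|kA|,|A^{(k)}|\}\leq|A|^{1+\varepsilon}$.
\end{Proposition}

We do not determine the best exponent in Theorem \ref{main}, and our constant $c$ is very small. The set $A=\{0,1\}^d$ satisfies
\begin{equation}\label{cube}
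A^{(k)}=A \ \ \text{and} \ \ |kA|=(k+1)^d=|A|^{\log(k+1)},
\end{equation}
and the examples in \cite{BSSZ2026} show that the exponent is $O(\log k/\log\log k)$ for large $k$, already when $R=\R$. The point of Theorem \ref{main} is its uniformity, and we claim no improvement when $R$ is a field.

If $d$ is fixed and $A$ has few products, then we obtain almost maximal expansion.

\begin{theorem}\label{few}
Let $d\geq1$ and $h\geq2$ be integers, and let $A\subseteq\C^d$ be a finite, non-empty set with $|A\cdot A|\leq K|A|$ for some $K\geq1$. Then, for an absolute constant $C>0$,
\[ |hA|\geq \frac{|A|^h}{(2^dK)^{Ch^6}}. \]
\end{theorem}

For $d=1$, a bound of this shape is contained in \cite{Mu2024, HMS2026}. What is new here is that the power of $K$ does not involve $d$. A loss which is exponential in $d$ cannot be avoided, as \eqref{cube} shows.

For fixed $d$ and $k=2$, a separate argument gives a reasonable explicit exponent.

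\begin{theorem}\label{expl}
There is an absolute constant $C>0$ such that for every $d\in\N$ and every finite, non-empty set $A\subseteq\C^d$, one has
\[ |A+A|\,|A\cdot A|\geq \frac{|A|^{5/2}}{(C\log 2|A|)^{5d/2}}. \]
\end{theorem}

In particular, the exponent $1+\delta/d$ in \eqref{diag} may be replaced by any number less than $5/4$, which is an improvement for every $d\geq2$.

Our last result allows nilpotent elements, and shows that they are the only obstruction to growth in the absence of torsion. We call a finite subset $X$ of a ring a \emph{$K$-approximate subring} if $0\in X=-X$ and $(X+X)\cup(X\cdot X)$ can be covered by $K$ additive translates of $X$. A subring is \emph{nilpotent} if, for some $n$, all products of $n$ of its elements vanish.

\begin{theorem}\label{approx}
There is an absolute constant $C>0$ such that the following holds for every $K$-approximate subring $X$ of a torsion-free ring $R$.
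\begin{enumerate}
\item If $R$ is commutative, then $X$ is covered by at most $K^C$ cosets of the nilradical of $R$.
\item In general, $X$ is covered by at most $2^{C(\log 2K)^7}$ additive cosets of a nilpotent subring of $R$.
\end{enumerate}
\end{theorem}

Approximate subrings of arbitrary rings have been studied by model-theoretic methods \cite{Kr2024, KM2026}, and nilpotence appears as the obstruction there as well. Theorem \ref{approx} is restricted to torsion-free rings, but it comes with explicit bounds. We have not been able to make the bound in part (2) polynomial.

The proof of Theorem \ref{main} rests on the central idea of \cite{Mu2024}, which goes back to Chang \cite{Ch2006, Ch2009}. A Freiman type theorem moves a set with few products into a multiplicative group of small rank, and there the subspace theorem controls all solutions of a linear equation apart from those with vanishing subsums. If this is done in each coordinate of $\C^d$ separately, then one pays for a group of rank $O(\log K)$ in each coordinate. The total loss is $K^{O(d)}$, which is useless when $d$ is large.

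We get around this in two steps. First, we apply the inverse theorem only once, in the group $(\C^{\times})^d$, and then reveal the coordinates one at a time. Once the earlier coordinates are fixed, the $i$th coordinate is confined to a coset of a group of some rank $r_i$, and $r_1+\dots+r_d=O(\log K)$. Since the bound from the subspace theorem is exponential in the rank, the total loss is now $(2^dK)^{O(1)}$. Secondly, we apply the inverse theorem to the \emph{additive} structure of $A$. It shows that a large part of $A$ is already separated by $O(\log K)$ of the coordinates, and so the remaining ones can be discarded. The factor $2^d$ then becomes $K^{O(1)}$, and we can also afford to fix the set of coordinates which vanish. This disposes of the zero divisors.

The paper is arranged as follows. In \S2, we reduce to the rings $\C^d$ and prove Proposition \ref{opt}. The results that we need from additive combinatorics, number theory and incidence geometry are collected in \S3. In \S4, we prove Lemma \ref{rank}, an energy estimate for subgroups of $(\C^{\times})^d$ of small rank, from which Theorems \ref{main} and \ref{few} are deduced in \S5. Theorems \ref{expl} and \ref{approx} are proved in \S6 and \S7 respectively.

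\textbf{Notation.} We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ if $|X|\leq CY$ for an absolute constant $C$; any other dependence is shown by a subscript. Logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. Rings are associative and have an identity, but subrings need not contain it. The \emph{rank} of an abelian group $\Gamma$ is $\dim_{\Q}(\Gamma\otimes\Q)$. In particular, the rank of $\Gamma$ is the sum of the ranks of $\Gamma'$ and $\Gamma/\Gamma'$, for any subgroup $\Gamma'$.

\section{Properties of reduced torsion-free rings}

We first note that it is enough to study the rings $\C^D$, provided that our bounds do not depend on $D$.

\begin{lemma}\label{embed}
Let $A$ be a finite subset of a non-zero, reduced, torsion-free commutative ring $R$. Then the subring generated by $A$ embeds in $\C^D$ for some $D\in\N$.
\end{lemma}

\begin{proof}
As $R$ is torsion-free, it embeds in $R\otimes\Q$. The latter is reduced, because each of its elements has a non-zero integer multiple in $R$. Let $S$ be the $\Q$-subalgebra generated by $A$ and $1$. Being Noetherian and reduced, $S$ has finitely many minimal primes $\mathfrak{p}_1,\dots,\mathfrak{p}_D$, and their intersection is zero. The field of fractions of each $S/\mathfrak{p}_i$ is finitely generated over $\Q$, and so it embeds in $\C$.
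\end{proof}

When the number of coordinates is small, zero divisors can be removed at little cost.

\begin{lemma}\label{supp}
Let $A\subseteq\C^d$ be finite and non-empty. Then there is a set $A_1\subseteq(\C^{\times})^d$ with $|A_1|\geq|A|/2^d$ such that $|jA_1|\leq|jA|$ and $|A_1^{(j)}|\leq|A^{(j)}|$ for every $j\in\N$.
\end{lemma}

\begin{proof}
Choose a subset of $A$ of size at least $|A|/2^d$ whose elements all vanish on exactly the same set of coordinates, and change these coordinates from $0$ to $1$. This change affects neither the size of the subset nor the sizes of its iterated sumsets and product sets.
\end{proof}

We close this section by showing that the hypotheses of Theorem \ref{main} are necessary.

\begin{proof}[Proof of Proposition \ref{opt}]
If $R$ is not torsion-free, then it has an element $a$ of prime additive order $p$. The set $A=\Z a$ has $p$ elements, and it satisfies $kA=A$ and $A^{(k)}\subseteq\Z a^k$. Since $pa^k=0$, both sets have at most $p$ elements.

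If $R$ is torsion-free but not reduced, then there is some $a\neq0$ with $a^2=0$. The set $A=\{a,2a,\dots,Na\}$ satisfies $|A|=N$, $|kA|\leq kN$ and $A^{(k)}=\{0\}$, and it remains to take $N$ large.
\end{proof}

\section{Preparatory lemmata}

We start with the Pl\"unnecke--Ruzsa inequality and Ruzsa's covering lemma, for which see \cite[Corollary 6.29 and Lemma 2.14]{TV2006}.

\begin{lemma}\label{pr}
Let $A,B$ be finite, non-empty subsets of an abelian group. If $|A+A|\leq K|A|$, then $|jA|\leq K^j|A|$ for all $j\in\N$. If $|A+B|\leq K|A|$, then $B$ is covered by at most $K$ translates of $A-A$.
\end{lemma}

Next is the weak polynomial Freiman--Ruzsa theorem of Gowers--Green--Manners--Tao \cite[Theorem 1.3]{GGMT2025}.

\begin{lemma}\label{pfr}
There are absolute constants $C_1,C_2>0$ such that the following holds. If $B\subseteq\Z^D$ is finite and non-empty with $|B+B|\leq K|B|$, then some $B_0\subseteq B$ with $|B_0|\geq K^{-C_1}|B|$ has an affine span of dimension at most $C_2\log K$.
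\end{lemma}

The group $(\C^{\times})^d$ has a large torsion subgroup, and so we need the following standard variant, which holds in every abelian group.

\begin{lemma}\label{cover}
There is an absolute constant $C_0>0$ such that the following holds. Let $K\geq3/2$, and let $B$ be a finite, non-empty subset of an abelian group $G$ with $|B+B|\leq K|B|$. Then $B$ is covered by at most $K^{C_0}$ cosets of a subgroup of rank at most $C_0\log K$.
\end{lemma}

\begin{proof}
We may suppose that $G$ is generated by $B$. Let $\pi:G\to\Z^D$ be the quotient by the torsion subgroup, and put $\overline{B}=\pi(B)$. Let $F$ be a largest intersection of $B$ with a fibre of $\pi$, so that $|B|\leq|F||\overline{B}|$. The set $B+B+F$ has at least $|F|$ elements in each of $|\overline{B}+\overline{B}|$ different fibres. By Lemma \ref{pr},
\[ |F||\overline{B}+\overline{B}|\leq|3B|\leq K^3|B|\leq K^3|F||\overline{B}|. \]
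Lemma \ref{pfr} now gives a set $B_0\subseteq\overline{B}$ with $|B_0|\geq K^{-3C_1}|\overline{B}|$ which lies in a coset of a subgroup $\Lambda$ of rank at most $3C_2\log K$. If $\overline{B}$ meets $t$ cosets of $\Lambda$, then $t|B_0|\leq|\overline{B}+B_0|\leq K^3|\overline{B}|$, and so $t\leq K^{3+3C_1}$. The group $\pi^{-1}(\Lambda)$ has the same rank as $\Lambda$, and $B$ meets $t$ of its cosets.
\end{proof}

Our input from number theory is the theorem of Evertse--Schlickewei--Schmidt \cite{ESS2002} on unit equations, a consequence of the subspace theorem, with the bound due to Amoroso--Viada \cite[Theorem 6.2]{AV2009}.

\begin{lemma}\label{subs}
Let $\Gamma\subseteq\C^{\times}$ be a subgroup of finite rank $r$, and let $c_1,\dots,c_l\in\C^{\times}$. At most $(8l)^{4l^4(l+lr+1)}$ tuples $(z_1,\dots,z_l)\in\Gamma^l$ satisfy $c_1z_1+\dots+c_lz_l=1$ and $\sum_{j\in J}c_jz_j\neq0$ for all non-empty $J\subseteq[l]$.
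\end{lemma}

The remaining two lemmata are needed only in \S\S6--7. The first is the Szemer\'edi--Trotter theorem over $\C$, due to T\'oth \cite{To2015} and Zahl \cite{Za2015}.

\begin{lemma}\label{st}
There are $O((mn)^{2/3}+m+n)$ incidences between any $m$ points and any $n$ complex lines in $\C^2$.
\end{lemma}

The second is the version of Freiman's theorem proved by Sanders \cite{Sa2013}, in which one may even take $l\ll(\log 2K)^{3+o(1)}$. The last inequality in it is \cite[Lemma 4.2]{Sa2013}.

\begin{lemma}\label{sanders}
Let $X$ be a finite, non-empty subset of a torsion-free abelian group $G$ with $|X+X|\leq K|X|$. Then there are a positive integer $l\ll(\log 2K)^{7/2}$, a symmetric convex body $Q\subseteq\R^l$, a homomorphism $\varphi:\Z^l\to G$ and a set $T\subseteq G$ such that $P=\varphi(\Z^l\cap Q)$ satisfies
\[ X\subseteq T+P,\qquad |T|\leq 2^{O(l)},\qquad |P|\leq 2^{O(l)}|X|,\qquad |P+P|\leq 2^{O(l)}|P|. \]
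\end{lemma}

\section{Energy estimates in subgroups of small rank}

Fix an integer $h\geq2$. For a finitely supported function $f$ on an additive abelian group, let $f^{*h}$ denote its $h$-fold convolution, and let $\|f\|_p$ be its $\ell^p$ norm. Given a subset $S$ of the group, define $D_h(S)$ to be the least $D\in[0,\infty]$ such that
\[ \|f^{*h}\|_2^2\leq D\|f\|_2^{2h} \]
for every non-negative function $f$ supported on a finite subset of $S$. This is a form of the $\Lambda(2h)$ constant, whose use in sum-product problems goes back to \cite{Ch2003, BC2004}. If $S$ is finite and non-empty, then taking $f$ to be the indicator function of $S$ and applying the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
|hS|\geq|S|^h/D_h(S).
\end{equation}

This section is devoted to the following estimate, in which $D_h$ refers to addition in $\C^d$. It is important that $r$ and $d$ are added here rather than multiplied.

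\begin{lemma}\label{rank}
Let $\Gamma$ be a subgroup of $(\C^{\times})^d$ of finite rank $r$, and let $S$ be contained in a coset of $\Gamma$. Then
\[ D_h(S)\leq 2^{C_3h^6(r+d)}, \]
where $C_3>0$ is an absolute constant.
\end{lemma}

We begin with the case $d=1$. This is a weighted form of the argument used in \cite{Ch2006, Mu2024}.

\begin{lemma}\label{one}
Lemma \ref{rank} holds when $d=1$.
\end{lemma}

\begin{proof}
Let $f\geq0$ be supported on a finite subset of $S$. Put $\epsilon_j=1$ for $1\leq j\leq h$ and $\epsilon_j=-1$ for $h<j\leq2h$. Then $\|f^{*h}\|_2^2$ is the sum of $f(x_1)\cdots f(x_{2h})$ over the solutions in $S$ of
\begin{equation}\label{eq}
\epsilon_1x_1+\dots+\epsilon_{2h}x_{2h}=0.
\end{equation}
For a non-empty set $I\subseteq[2h]$, call $(x_j)_{j\in I}\in S^{I}$ \emph{minimal} if $\sum_{j\in I}\epsilon_jx_j=0$ and no non-empty proper subsum vanishes. Let $T(I)$ be the sum of $\prod_{j\in I}f(x_j)$ over all minimal tuples. Every solution of \eqref{eq} splits into minimal tuples, and each of these has at least two entries since $0\notin S$. Hence
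\begin{equation}\label{part}
\|f^{*h}\|_2^2\leq\sum_{\mathcal{P}}\prod_{I\in\mathcal{P}}T(I),
\end{equation}
where $\mathcal{P}$ runs over the partitions of $[2h]$ into sets of size at least two.

Let $|I|=m\geq2$ and fix $i\in I$. For a minimal tuple, the ratios $z_j=x_j/x_i$ lie in $\Gamma$ and satisfy
\[ \sum_{j\in I\setminus\{i\}}(-\epsilon_i\epsilon_j)z_j=1, \]
with no vanishing subsum. By Lemma \ref{subs}, there are at most $2^{O(m^6(r+1))}$ possibilities for $(z_j)_{j\in I}$. For each of them, H\"older's inequality gives
\[ \sum_{x\in\C^{\times}}\prod_{j\in I}f(xz_j)\leq\|f\|_m^m\leq\|f\|_2^m. \]
Therefore $T(I)\leq2^{O(m^6(r+1))}\|f\|_2^m$. In \eqref{part}, we have $\sum_{I\in\mathcal{P}}|I|^6\leq(2h)^6$, and there are at most $(2h)^{2h}$ partitions. The lemma follows.
\end{proof}

To pass to several coordinates, we use the familiar fact that $\Lambda(2h)$ constants are submultiplicative along fibres; compare \cite{BC2004, PZ2021}.

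\begin{lemma}\label{fibre}
Let $G_1,G_2$ be abelian groups and let $S\subseteq G_1\times G_2$ be non-empty. Let $S'$ be the projection of $S$ to $G_1$, and write $S_x=\{y\in G_2:(x,y)\in S\}$. Then
\[ D_h(S)\leq D_h(S')\sup_{x\in S'}D_h(S_x). \]
\end{lemma}

\begin{proof}
Denote the supremum by $D$, which we may assume to be finite. Given $f\geq0$ supported on a finite subset of $S$, put $f_x(y)=f(x,y)$ and $g(x)=\|f_x\|_2$. Then $g$ is supported on $S'$ and $\|g\|_2=\|f\|_2$. Regard $G_2$ as a discrete group. By Parseval's identity and H\"older's inequality on its dual,
\[ \|f_{x_1}*\dots*f_{x_h}\|_2^2\leq\prod_{j=1}^h\|f_{x_j}^{*h}\|_2^{2/h}\leq D\prod_{j=1}^hg(x_j)^2. \]
For each $s\in G_1$, the function $f^{*h}(s,\cdot)$ is the sum of $f_{x_1}*\dots*f_{x_h}$ over all $x_1,\dots,x_h$ with $x_1+\dots+x_h=s$. The triangle inequality therefore gives $\|f^{*h}(s,\cdot)\|_2\leq D^{1/2}g^{*h}(s)$. Squaring and summing over $s$, we obtain
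\[ \|f^{*h}\|_2^2\leq D\|g^{*h}\|_2^2\leq D\,D_h(S')\|f\|_2^{2h}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma \ref{rank}]
Let $C_3$ be the constant from Lemma \ref{one}. We induct on $d$, so let $d\geq2$ and let $S$ be non-empty. Write $\Gamma_1\subseteq\C^{\times}$ for the projection of $\Gamma$ to the first coordinate, and put
\[ \Gamma_2=\{y\in(\C^{\times})^{d-1}:(1,y)\in\Gamma\}. \]
Since $\Gamma_2$ is isomorphic to the kernel of this projection, the ranks $r_1,r_2$ of $\Gamma_1,\Gamma_2$ satisfy $r_1+r_2=r$.

The projection of $S$ to the first coordinate lies in a coset of $\Gamma_1$. If $(x,y)$ and $(x,y')$ both belong to $S$, then $y'/y\in\Gamma_2$, and so each fibre of $S$ lies in a coset of $\Gamma_2$. Lemmata \ref{one} and \ref{fibre}, together with the inductive hypothesis, now give
\[ D_h(S)\leq2^{C_3h^6(r_1+1)}\,2^{C_3h^6(r_2+d-1)}=2^{C_3h^6(r+d)}. \qedhere \]
\end{proof}

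\section{Proofs of Theorems \ref{main} and \ref{few}}

We first combine Lemma \ref{rank} with the inverse theorem in its multiplicative form. For later use, we allow the set with few products to be much larger than $A$.

\begin{lemma}\label{mult}
Let $K\geq3/2$ and $h\geq2$. Let $A,B\subseteq(\C^{\times})^d$ be finite, non-empty sets such that $|B\cdot B|\leq K|B|$ and $\lambda\cdot A\subseteq B$ for some $\lambda\in(\C^{\times})^d$. Then
\[ |hA|\geq|A|^h(2^dK)^{-O(h^6)}. \]
\end{lemma}

\begin{proof}
By Lemma \ref{cover}, the set $B$, and hence also $A$, is covered by at most $K^{C_0}$ cosets of a subgroup of $(\C^{\times})^d$ of rank at most $C_0\log K$. One of these cosets contains a set $S\subseteq A$ with $|S|\geq|A|K^{-C_0}$. Using \eqref{cs} and Lemma \ref{rank}, we get
\[ |hA|\geq|hS|\geq|A|^hK^{-C_0h}\,2^{-C_3h^6(C_0\log K+d)}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{few}]
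The set $A_1$ given by Lemma \ref{supp} satisfies $|A_1\cdot A_1|\leq2^dK|A_1|$. We apply Lemma \ref{mult} with both of its sets equal to $A_1$, and find that
\[ |hA|\geq|hA_1|\geq(|A|/2^d)^h(4^dK)^{-O(h^6)}\geq|A|^h(2^dK)^{-O(h^6)}. \qedhere \]
\end{proof}

The next lemma uses the additive form of the inverse theorem to reduce the number of coordinates. Its conclusion does not involve $D$.

\begin{lemma}\label{add}
Let $K\geq3/2$. Let $A,B\subseteq\C^D$ be finite, non-empty sets such that $|B+B|\leq K|B|$ and $B$ contains an additive translate of $A$. Then there are a positive integer $d\ll\log K$ and a set $A_1\subseteq(\C^{\times})^d$ with $|A_1|\geq|A|K^{-O(1)}$ such that
\begin{equation}\label{dom}
|jA_1|\leq|jA| \ \ \text{and} \ \ |A_1^{(j)}|\leq|A^{(j)}| \qquad (j\in\N).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{cover}, some $A'\subseteq A$ with $|A'|\geq|A|K^{-C_0}$ lies in a coset of an additive subgroup of rank at most $C_0\log K$. The complex span $V$ of this subgroup has dimension at most $C_0\log K$. The restrictions of the coordinate functions span the dual of $V$, and so we may choose $d=\max\{1,\dim V\}$ of them for which the projection $\pi:\C^D\to\C^d$ is injective on $V$. In particular, $|\pi(A')|=|A'|$.

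Since $\pi$ is a ring homomorphism, the iterated sumsets and product sets of $\pi(A')$ are no larger than those of $A$. We finish by applying Lemma \ref{supp} to $\pi(A')$, noting that $2^d\leq K^{O(1)}$.
\end{proof}

We can now prove our main result. As in \cite[\S6]{Mu2024}, sets with small doubling are found by pigeonholing over iterated sumsets and product sets.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $|A|\geq2$ and, by Lemma \ref{embed}, that $A\subseteq\C^D$. Put
\[ M=\max\{|kA|,|A^{(k)}|\},\qquad l=\lfloor\log k\rfloor\geq1,\qquad K=(M/|A|)^{1/l}. \]
The quantity $|jA|$ is non-decreasing in $j$, and so $|2^lA|\leq M=K^l|A|$. Hence there is some $0\leq i<l$ with $|2^{i+1}A|\leq K|2^iA|$. In other words, $B=2^iA$ satisfies $|B+B|\leq K|B|$. As $\C^D$ is torsion-free and $|B|\geq2$, we also have $|B+B|\geq2|B|-1\geq3|B|/2$, which shows that $K\geq3/2$.

The set $B$ contains a translate of $A$. Lemma \ref{add} therefore gives $d\ll\log K$ and a set $A_1\subseteq(\C^{\times})^d$ which satisfies \eqref{dom} and $|A_1|\geq|A|K^{-O(1)}$. Because $A_1$ lies in a group, $|A_1^{(j)}|$ is non-decreasing in $j$, and thus
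\[ |A_1^{(2^l)}|\leq|A_1^{(k)}|\leq M\leq K^{l+O(1)}|A_1|. \]
It follows that for some $0\leq i'<l$, the set $B'=A_1^{(2^{i'})}$ satisfies $|B'\cdot B'|\leq K^{O(1)}|B'|$. Moreover, $B'$ contains a dilate of $A_1$. Since $2^d\leq K^{O(1)}$, Lemma \ref{mult} shows that for every $2\leq h\leq k$,
\[ K^l|A|=M\geq|hA|\geq|hA_1|\geq|A|^hK^{-C_4h^6}, \]
where $C_4>0$ is absolute. Recalling the definition of $K$, we may rewrite this as
\begin{equation}\label{fin}
(M/|A|)^{1+C_4h^6/l}\geq|A|^{h-1}.
\end{equation}
We choose $h=\max\{2,\lfloor l^{1/6}\rfloor\}$. Then $h\leq k$ and $h^6\leq64l$, while $h-1\geq l^{1/6}/3\gg(\log k)^{1/6}$. With this choice, \eqref{fin} gives $M/|A|\geq|A|^{c(\log k)^{1/6}}$ for an absolute constant $c>0$.
\end{proof}

\section{Proof of Theorem \ref{expl}}

Here we again reveal the coordinates one at a time, now by means of the chain rule for the Shannon entropy $H$, much as in the fibring arguments of \cite{GGMT2025}. The estimate needed for a single coordinate is an entropy form of an argument of Elekes \cite{El1997}.

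\begin{lemma}\label{ent}
Let $u$ and $v$ be independent random variables, each uniformly distributed on some $N$-element subset of $\C^{\times}$. Then
\[ H(u+v)+H(uv)\geq\tfrac52\log N-O(1). \]
\end{lemma}

\begin{proof}
Let $v'$ be a copy of $v$ independent of $(u,v)$, and put $Z=(u+v,uv')$. As $H(Z)\leq H(u+v)+H(uv)$, it is enough to bound $H(Z)$ from below.

The point $Z$ lies on the line $y=v'(x-v)$. There are $N^2$ such lines, and the point and the line together determine $(u,v,v')$. By Lemma \ref{st}, every finite set $\mathcal{P}\subseteq\C^2$ therefore satisfies
\[ \mathbb{P}(Z\in\mathcal{P})\ll N^{-3}\big(|\mathcal{P}|^{2/3}N^{4/3}+|\mathcal{P}|+N^2\big). \]
Write $p(z)=\mathbb{P}(Z=z)$, and for $t\geq0$ let $\mathcal{P}_t=\{z:p(z)\geq2^tN^{-5/2}\}$. Then $|\mathcal{P}_t|\leq2^{-t}N^{5/2}$, and so $\mathbb{P}(Z\in\mathcal{P}_t)\ll2^{-2t/3}+N^{-1}$. Also, $\mathcal{P}_t$ is empty when $t>\frac52\log N$. Consequently,
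\[ \tfrac52\log N-H(Z)=\mathbb{E}\log\big(N^{5/2}p(Z)\big)\leq\int_0^{\frac52\log N}\mathbb{P}(Z\in\mathcal{P}_t)\,dt\ll1. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{expl}]
Let $A_1\subseteq(\C^{\times})^d$ be given by Lemma \ref{supp}, and put $L=\log 2|A|$. By an \emph{$i$-prefix} of a set we mean the tuple formed by the first $i$ coordinates of one of its elements. We claim that there are $N_1,\dots,N_d\in\N$ and a set $A_2\subseteq A_1$ with $|A_2|\geq|A_1|/(2L)^d$ such that, for each $i\in[d]$, every $(i-1)$-prefix of $A_2$ extends to exactly $N_i$ different $i$-prefixes.

We arrange this for $i=d,d-1,\dots,1$ in turn. At stage $i$, all $i$-prefixes of the current set belong to the same number of its elements. Sort the $(i-1)$-prefixes into at most $L$ classes according to the value of $\lfloor\log n\rfloor$, where $n$ is the number of extensions to an $i$-prefix. Keep the class which accounts for the most elements, and let $N_i=2^{\lfloor\log n\rfloor}$ for this class. For each of its members, keep exactly $N_i$ extensions, together with all the elements having them as prefixes. This preserves what was arranged at the earlier stages and retains a proportion at least $1/(2L)$ of the set, which proves the claim.

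Let $X$ and $Y$ be independent and uniformly distributed on $A_2$, and write $X_{<i}=(X_1,\dots,X_{i-1})$. Since conditioning does not increase entropy, the chain rule gives
\[ H(X+Y)+H(XY)\geq\sum_{i=1}^d\big(H(X_i+Y_i\mid X_{<i},Y_{<i})+H(X_iY_i\mid X_{<i},Y_{<i})\big). \]
Given the values of $X_{<i}$ and $Y_{<i}$, the variables $X_i$ and $Y_i$ are independent and uniform on $N_i$-element subsets of $\C^{\times}$. As $|A_2|=N_1\cdots N_d$, Lemma \ref{ent} yields
\[ \log\big(|A+A||A\cdot A|\big)\geq H(X+Y)+H(XY)\geq\tfrac52\log|A_2|-O(d). \]
The theorem follows because $|A_2|\geq|A|/(4L)^d$.
\end{proof}

\section{Proof of Theorem \ref{approx}}

The commutative case will follow at once from Theorem \ref{main}. For the general case, we show that the directions in which $X$ has many collinear points generate a nilpotent algebra. This requires the following well-known consequence of the Szemer\'edi--Trotter theorem.

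\begin{lemma}\label{dil}
Let $U,V\subseteq\Q$ be finite sets with $|U|,|V|\geq2$. Then $|U\cdot V+U\cdot V|\gg|U||V|^{1/2}$.
\end{lemma}

\begin{proof}
Put $S=U\cdot V+U\cdot V$. As $|S|\geq|V|$, we may assume that $|U|$ exceeds a large constant. Fix a non-zero $v_0\in V$. The $|U||V|$ lines $y=uv_0+vx$, with $u\in U$ and $v\in V$, are distinct, and each contains $|U|$ points of $U\times S$. Lemma \ref{st} gives
\[ |U|^2|V|\ll(|U|^2|V||S|)^{2/3}+|U||S|+|U||V|. \]
The last term can be absorbed into the left hand side, and either of the other two terms leads to the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Suppose first that $R$ is commutative, and let $\pi$ be the quotient map by its nilradical. The ring $\pi(R)$ is reduced. It is also torsion-free, since if $nx$ is nilpotent for some $n\in\N$, then so is $x$. The set $Y=\pi(X)$ is a $K$-approximate subring of $\pi(R)$, and so $|Y+Y|,|Y\cdot Y|\leq K|Y|$. Theorem \ref{main} with $k=2$ gives $|Y|\leq K^{1/c}$, which is part (1).

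For part (2), we work in $R_{\Q}=R\otimes\Q$, which contains $R$. For non-zero $x\in R_{\Q}$, define
\[ \ell(x)=|\Q x\cap(X+X)|. \]
Since $X-X=X+X$, taking differences within a single translate shows that
\begin{equation}\label{line}
\ell(x)\geq|S|/M \ \ \text{whenever $S\subseteq\Q x$ is covered by $M$ translates of $X$.}
\end{equation}

Suppose that $xy\neq0$ and $\ell(x),\ell(y)\geq2$. Let $U,V\subseteq\Q$ be the sets with $Ux=\Q x\cap(X+X)$ and $Vy=\Q y\cap(X+X)$. The set $(U\cdot V+U\cdot V)xy$ is contained in the sum of eight copies of $X\cdot X$. This sum is covered by $K^8$ translates of $8X$, and hence by $K^{15}$ translates of $X$. By \eqref{line} and Lemma \ref{dil},
\[ \ell(xy)\gg K^{-15}\ell(x)\ell(y)^{1/2}. \]
Thus there is a number $L$ with $2\leq L\ll K^{30}$ such that $\ell(xy)\geq2\ell(x)$ whenever $xy\neq0$, $\ell(x)\geq2$ and $\ell(y)\geq L$.

Call a non-zero element $y\in R_{\Q}$ \emph{rich} if $\ell(y)\geq L$. By induction, a non-zero product $w$ of $n$ rich elements satisfies $\ell(w)\geq2^n$. As $\ell(w)\leq|X+X|$, every product of more than $\log|X+X|$ rich elements must vanish. Hence the $\Q$-span $\mathcal{N}$ of all non-empty products of rich elements is a nilpotent subring of $R_{\Q}$.

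It remains to show that $X$ meets few cosets of $\mathcal{N}$. Let $l,Q,\varphi,T$ and $P$ be given by Lemma \ref{sanders}. We have
\[ |X+P|\leq|T||P+P|\leq2^{O(l)}|X|. \]
By Lemma \ref{pr}, the set $P$ is covered by $2^{O(l)}$ translates of $X-X$, and therefore by $M\leq2^{O(l)}K$ translates of $X$. Put $m=\lceil ML\rceil$.

Let $a,b\in\Z^l\cap Q$ be congruent modulo $m$, and set $z=(a-b)/m\in\Z^l$. Since $Q$ is convex and symmetric, it contains $(a-b)/2$, and so it contains $jz$ for every integer $j$ with $|j|\leq m/2$. If $\varphi(z)\neq0$, then $P$ contains at least $m$ multiples of $\varphi(z)$, and \eqref{line} shows that $\varphi(z)$ is rich. In either case, $\varphi(a)-\varphi(b)=m\varphi(z)\in\mathcal{N}$.

It follows that $P$ meets at most $m^l$ cosets of $\mathcal{N}$. The number of cosets of $\mathcal{N}$ which meet $X$ is therefore at most
\[ |T|m^l\leq2^{O(l(l+\log 2K))}\leq2^{O((\log 2K)^7)}. \]
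Two elements of $X$ in the same coset differ by an element of $\mathcal{N}\cap R$, which is a nilpotent subring of $R$. This proves part (2).
\end{proof}

\end{document}
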